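\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Isom}{\mathrm{Isom}}

\title{Surface groups whose limit sets are not locally connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a closed surface group that acts discretely and faithfully on a real hyperbolic space $\Hy^d$ with a limit set that is connected but not locally connected. We also embed every one-ended torsion-free hyperbolic group in a hyperbolic group so that its limit set is not locally connected.
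\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Our results}

Connected limit sets have a strong record of being locally connected. For finitely generated Kleinian groups acting on $\Hy^3$ this was a long-standing problem, and Mj \cite{Mj14} proved that they always are. The boundary of a one-ended hyperbolic group is also locally connected, by work of Bestvina--Mess, Bowditch and Swarup \cite{BM91, Swa96}. These two theorems leave a question open. Must a connected limit set be locally connected for a finitely generated discrete subgroup of $\Isom(\Hy^d)$ with $d>3$, or for a finitely generated subgroup of a hyperbolic group?

The answer is no in both settings, even for surface groups. Our main result is:

\begin{mainthm}\label{thm:A}
For some $d$, there is a convex cocompact subgroup of $\Isom(\Hy^d)$ containing a closed orientable surface group whose limit set in $S^{d-1}$ is connected but not locally connected.
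\end{mainthm}

If we ask only that the ambient group be hyperbolic, then we can prescribe the subgroup:

\begin{mainthm}\label{thm:B}
Every one-ended torsion-free hyperbolic group $H$ embeds in a hyperbolic group $\Gamma$ so that the limit set of $H$ in $\partial\Gamma$ is connected but not locally connected.
\end{mainthm}

Both theorems come from a single explicit small-cancellation group $G$ with a free subgroup $K$. Theorem~\ref{thm:seed} divides the Cayley tree of $K$ into two parts whose limit sets in $\partial G$ touch at exactly one point. That point is fixed by a basis element of $K$ whose axis avoids the first part. We believe this to be of interest in itself.

\subsubsection*{Background}
The route to local connectivity in dimension three goes through \emph{Cannon--Thurston maps}, meaning continuous extensions $\partial H\to\partial\Gamma$ of an orbit map. Such a map presents the limit set as a continuous image of $\partial H$. Cannon and Thurston \cite{CT07} constructed one for the fibre of a closed fibred hyperbolic $3$-manifold. Minsky \cite{Min94} treated surface groups of bounded geometry, and McMullen \cite{McM01} treated punctured tori. Mj \cite{Mj14} settled all surface groups and, using a reduction of Anderson and Maskit \cite{AM96}, deduced the theorem quoted above. Among subgroups of hyperbolic groups, Mitra (Mj) constructed Cannon--Thurston maps for normal hyperbolic subgroups \cite{Mit98a} and for vertex groups of graphs of hyperbolic groups with quasi-isometrically embedded edge groups \cite{Mit98b}. The survey \cite{Mj18} describes this theory, and \cite{Kap08} describes how Kleinian groups behave in higher dimensions.

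The work closest to ours concerns the failure of these maps. Baker and Riley \cite{BR13} found a free subgroup of a $C'(1/6)$ group with no Cannon--Thurston map. Matsuda and Oguni \cite{MO14} transferred this behaviour to every non-elementary hyperbolic group. The recent preprint \cite{X26} gives a free subgroup without a Cannon--Thurston map inside a convex cocompact real hyperbolic group. However, the absence of an equivariant parametrization does not by itself constrain the topology of a limit set. We know of no earlier example of a connected limit set that fails to be locally connected, in either of our two settings.

\subsubsection*{Application to Cannon--Thurston maps}
In our examples there is no parametrization at all, equivariant or otherwise.

\begin{maincor}\label{cor:C}
\begin{enumerate}
\item In Theorems~\ref{thm:A} and \ref{thm:B}, no continuous map takes the boundary of the subgroup onto its limit set. In particular, there is a discrete, faithful, purely loxodromic action of a closed surface group on some $\Hy^d$ with no Cannon--Thurston map.
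\item There is a finite-rank free subgroup of a hyperbolic group whose limit set is connected but not locally connected.
\end{enumerate}
\end{maincor}

\begin{proof}
The boundary of the subgroup is a locally connected continuum, and so is each of its continuous Hausdorff images. This gives (1). For (2), apply Theorem~\ref{thm:B} to a hyperbolic free-by-cyclic group $H$, such as those of \cite{Bri00}. The free kernel is an infinite normal subgroup of $H$, so it has the same limit set as $H$.
\end{proof}

\subsubsection*{Innovations}
We build on Dani and Riley's construction of subgroups with fractional distortion \cite{DR24}. They modify the Rips construction \cite{Rip82, Wis03} so that its \emph{noise} letters can cross other letters in only one direction. They use two families of noise with different rules of passage, and they play two growth rates of one free-group automorphism against each other. The subgroup they obtain is free rather than normal, and the places its noise can reach are tightly controlled.

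We use that control to prescribe a limit set instead of a distortion function. A single substitution $\sigma$ enters our presentation twice. One stable letter applies $\sigma$, while another undoes it and emits noise. The new ingredient is this second letter. Its powers let noise through along a non-regular set of words that accumulates at only one boundary point. We verify this with an infinite labelled graph that is closed under Dehn's algorithm.

Our passage to $\Hy^d$ (Proposition~\ref{prop:coxeter}) is a variation on M.~Kapovich's use of separability to represent polygons of finite groups \cite{Kap05} and on Haglund and Wise's labelling of walls in finite covers \cite{HW08}. We include a proof of the version we need.

\subsubsection*{Next steps}
Our $d$ comes from a separability argument and we have no bound on it. In particular, we do not know whether Theorem~\ref{thm:A} holds with $d=4$. Nor do we know whether our limit sets are path-connected.

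\subsubsection*{The organization of this article}
Section~\ref{sec:prelim} gives a criterion for local connectivity to fail, and Section~\ref{sec:motivation} explains how we came to our group. Section~\ref{sec:groups} defines $G$ and $K$ and states Theorem~\ref{thm:seed}. Sections~\ref{sec:lower} and \ref{sec:upper} prove that theorem by bounding an intersection of limit sets from below and from above. Section~\ref{sec:leverage} deduces Theorems~\ref{thm:B} and \ref{thm:A}.

\subsection{Preliminaries}\label{sec:prelim}

We write $F(S)$ for the free group on $S$ and $\varnothing$ for the empty word. A word is \emph{positive} if it contains no inverse letters.

Let $\Gamma$ be a hyperbolic group. The \emph{limit set} $\Lambda(A)$ of a subset $A\subseteq\Gamma$ is the set of its accumulation points in $\partial\Gamma$. An element $g$ of infinite order has fixed points $g^{\pm\infty}=\lim_{n\to\pm\infty}g^n$. We use the following standard facts; see \cite{BH99} for background.
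\begin{itemize}
\item If both endpoints of a sequence of uniform quasi-geodesics converge to $\zeta\in\partial\Gamma$, then so does any sequence of points chosen on them.
\item The group $\langle g\rangle$ acts properly and cocompactly on $\partial\Gamma\ssm\{g^{\pm\infty}\}$. Two elements of infinite order that share a fixed point have a common non-trivial power.
\item If $G<\Gamma$ is quasiconvex, then $\partial G$ embeds in $\partial\Gamma$. Moreover, there is $D$ such that any nearest-point projection $\rho\colon\Gamma\to G$ has this property: when $d(\rho(g),\rho(g'))>D$, every geodesic from $g$ to $g'$ passes within $D$ of both $\rho(g)$ and $\rho(g')$.
\end{itemize}

\begin{lemma}\label{lem:connected}
If $H<\Gamma$ is finitely generated and one-ended, then $\Lambda(H)$ is connected.
\end{lemma}

\begin{proof}
Otherwise split $\Lambda(H)$ into two disjoint non-empty closed sets, and take disjoint closed neighbourhoods $N_1,N_2$ of them in $\Gamma\cup\partial\Gamma$. Each $N_i$ contains infinitely many elements of $H$, and their union contains all but finitely many. Sequences a bounded distance apart have the same limit points, so only finitely many edges of a Cayley graph of $H$ join $N_1$ to $N_2$. Thus $H$ has more than one end.
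\end{proof}

The next lemma is how we will detect the failure of local connectivity.

\begin{lemma}\label{lem:criterion}
Suppose $H<\Gamma$ and $\beta\in H$ has infinite order. Let $\Omega=\partial\Gamma\ssm\{\beta^{\pm\infty}\}$. Suppose $\Lambda(H)=A\cup A'$ for closed sets $A$ and $A'$ such that
\begin{enumerate}
\item $\beta^jA\subseteq A'$ for all $j\neq0$,
\item $A\cap A'\cap\Omega$ is contained in a compact subset of $\Omega$, and
\item $A\cap\Omega$ is not contained in a compact subset of $\Omega$.
\end{enumerate}
Then $\Lambda(H)$ is not locally connected.
\end{lemma}

\begin{proof}
Take $a_n\in A\cap\Omega$ leaving every compact subset of $\Omega$. By cocompactness, there are integers $j_n$ such that the points $\beta^{j_n}a_n$ stay in a compact subset of $\Omega$. Necessarily $|j_n|\to\infty$. Pass to a subsequence so that the $j_n$ are distinct and $\beta^{j_n}a_n\to\xi\in\Lambda(H)\cap\Omega$.

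Let $U\subseteq\Omega$ be a compact neighbourhood of $\xi$ in $\Lambda(H)$. By (2) and properness, $U$ misses $\beta^j(A\cap A')$ when $|j|$ is large. Suppose $V\subseteq U$ is a connected neighbourhood of $\xi$ in $\Lambda(H)$. For large $n$, the closed sets $\beta^{j_n}A$ and $\beta^{j_n}A'$ partition $V$, and the first contains $\beta^{j_n}a_n\in V$. So $V$ misses $\beta^{j_n}A'$. But for large $m>n$ the point $\beta^{j_m}a_m$ lies in $V$, and by (1) it lies in $\beta^{j_n}A'$. This is a contradiction.
\end{proof}

\subsection{Motivation for our construction}\label{sec:motivation}

This section is informal, and the proofs do not depend on it.

Lemma~\ref{lem:criterion} asks for a branch $A$ of the limit set that reaches all the way to the repelling point $\beta^{-\infty}$ but is otherwise almost disjoint from its $\beta$-translates. The sets $\beta^jA$ are then large and accumulate like the teeth of a comb.

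Reaching $\beta^{-\infty}$ is not hard. Let $\beta$ act on $F(S)$ by a positive substitution $\sigma$, so that $\sigma^n(s)=\beta^{-n}s\beta^n$. Add noise letters $X$ and relations that put $sxs^{-1}$ in $F(X)$ for all $s\in S$ and $x\in X$. Then the elements $\sigma^n(s)\,x\,\sigma^n(s)^{-1}$ of $F(X)$ converge to $\beta^{-\infty}$. This is, in essence, the mechanism of \cite{BR13}. But noise now passes along \emph{every} positive word on $S$. So the limit set of $F(X)$ shares the endpoints of many positive rays with its $\beta$-translate, and the teeth of the comb stick together.

We would like noise to pass along the words $\sigma^n(s)$ and little else. A finite automaton cannot arrange this, since it would also accept eventually periodic rays. A stack of $n$ automata can do it. We introduce a letter $\delta$ that reads $\sigma(s)$ and writes $s$, padded with noise from a second family $Y$. Across each $\delta$ the number of $S$-letters shrinks by the factor by which $\beta$ would expand it, while the total length grows. That growth keeps the group hyperbolic. Finally, we let $X$-noise pass along $Y$-letters but not along $S$-letters. So a word on $S$ conducts noise only if some power of $\delta$ decodes it completely. The words for which this happens form a set $T$ whose only limit point is $\beta^{-\infty}$.

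\section{Our groups}\label{sec:groups}

\subsection{The definition}\label{sec:defn}

Fix $\ell=109$. Following Wise \cite{Wis98}, we use large alphabets so that our noise words repeat no two-letter subword. Given $J\geq1$, take letters $z_i$ indexed by $i\in\Z/2\ell J\Z$. For each $i$ and each $0\leq j<J$, let $R(i,j)$ be the positive word of length $\ell$ that starts with $z_i$ and whose index then increases by
\[
j\ell+2,\quad j\ell+3,\quad\ldots,\quad j\ell+\ell
\]
in turn. We call these the \emph{Rips words} on an \emph{alphabet of type $J$}. There are $J$ times as many of them as there are letters. A two-letter subword determines $j$, its position in the word, and $i$. So no two-letter subword occurs twice among them. Also, adjacent indices never differ by $0$ or $\pm1$.

Let $S=\{s_i\}$ be an alphabet of type $1$, and define $\sigma(s_i)=R(i,0)$. The words $\sigma(s)$, for $s\in S$, have distinct first letters and distinct last letters. So $\sigma$ defines an injective endomorphism of $F(S)$. Let $P$ be the set of proper prefixes of these words, including $\varnothing$. Let $Y$ be an alphabet of type $|P|+1$, and let $X$ be an alphabet of type $|Y|$.

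Define a directed labelled graph $E$ with vertex set $P$ and the following edges.
\begin{itemize}
\item For $a\in S$, there is an edge $v\to va$ labelled $a$ whenever $v$ and $va$ are both in $P$.
\item For $a\in S$, there is an edge $v\to\varnothing$ labelled $a$ whenever $va=\sigma(s)$ for some $s\in S$. We call this the \emph{closing edge} for $s$.
\item At every vertex there is a loop labelled $y$ for each $y\in Y$.
\end{itemize}
Then $E$ is \emph{folded}: no vertex has two incoming edges, or two outgoing edges, with the same label. It has $\ell|S|+|P||Y|\leq(|P|+1)|Y|$ edges, so we may assign a different Rips word on $Y$ to each edge $e$. Let $\omega(e)$ be that word, except that if $e$ is the closing edge for $s$, we replace its middle letter by $s$. Likewise assign a different Rips word $X_{x,y}$ on $X$ to each pair $(x,y)\in X\times Y$.

Our group $G$ has generators $\beta$, the letters of $S$, $Y$ and $X$, and a letter $\delta_v$ for each $v\in P$. Its defining relations are
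\begin{align}
\beta^{-1}s\beta &= \sigma(s) &&\text{for } s\in S, \tag{R1}\\
\delta_v^{-1}a\,\delta_{v'} &= \omega(e) &&\text{for each edge } e\colon v\to v' \text{ of } E, \text{ with label } a, \tag{R2}\\
y\,x\,y^{-1} &= X_{x,y} &&\text{for } x\in X,\ y\in Y. \tag{R3}
\end{align}
Each has a \emph{short side} of length $3$ and a \emph{long side} of length $109$, so each relator has length $112$. The exponent sum of $\beta$ defines a homomorphism $G\to\Z$, which we call \emph{height}.

Write $\delta=\delta_\varnothing$, and define
\[
K_1=\langle\delta,X\rangle\qquad\text{and}\qquad K=\langle\beta,\delta,X\rangle.
\]

\begin{thm}\label{thm:seed}
The group $G$ is hyperbolic, and $K$ is free on $\{\beta,\delta\}\cup X$. Let $K^-$ consist of $1$ and the elements of $K$ whose reduced words begin with $\beta^{\pm1}$, and let $K^+=K\ssm K^-$. Then
\[
\Lambda(K^+)\cap\Lambda(K^-)=\{\beta^{-\infty}\},
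\]
and $\beta^{-\infty}$ is a limit of points of $\Lambda(K^+)\ssm\{\beta^{\pm\infty}\}$.
\end{thm}

\subsection{Consequences of small-cancellation}

\begin{lemma}\label{lem:pieces}
A two-letter subword of a long side occurs nowhere else in the relators or their inverses, read cyclically. The presentation of $G$ satisfies $C'(1/20)$, and so $G$ is hyperbolic.
\end{lemma}

\begin{proof}
The Rips words repeat no two-letter subword. The two-letter subwords created by substituting $s$ into an $\omega(e)$ occur once each, as $s$ has only one closing edge. Any other pair of adjacent letters in a relator involves $\beta$ or some $\delta_v$, or else consists of an $X$-letter and a $Y$-letter. No long side contains such a pair. This proves the first claim. It follows that a piece has at most five letters, and $5<112/20$.
\end{proof}

Call an edge path in a $2$-complex \emph{taut} if it does not backtrack and never follows the boundary of a face for more than three quarters of that face's perimeter. So a freely reduced word on the generators of $G$ is taut when it shares no subword of more than $84$ letters with a cyclic permutation of a relator or its inverse.

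\begin{lemma}\label{lem:taut}
In a simply connected $C'(1/20)$ $2$-complex, the length of a taut path is at most five times the distance between its endpoints in the $1$-skeleton. So taut paths are uniform quasi-geodesics, and a non-trivial taut path is not closed.
\end{lemma}

\begin{proof}
Let $\alpha$ be taut, and let $\gamma$ be a geodesic with the same endpoints. Then $\gamma$ is taut too. Take a reduced disc diagram with boundary $\alpha\gamma^{-1}$. A \emph{shell} is a face whose boundary consists of an arc of the boundary circuit and at most three pieces. By \cite[Theorem~9.4]{MW02}, the diagram is a point, a single face, or a ladder, or else it has at least three spurs or shells. Here a ladder is a chain of faces and edges, each meeting only its neighbours.

The outer arc of a shell makes up more than $17/20$ of its perimeter, so it must have one of the two endpoints of $\alpha$ in its interior. The tip of a spur must also be one of those two points. So there are at most two spurs or shells, and if the diagram is a ladder, then $\alpha$ and $\gamma$ run along its two sides.

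In every case, then, each face is bounded by an arc of $\alpha$, an arc of $\gamma$, and at most two pieces. The first arc is at most $15/20$ of the perimeter, so the second is at least $3/20$ of it. Edges in no face belong to both paths. Summing gives $|\alpha|\leq5|\gamma|$.
\end{proof}

\subsection{HNN-structures}

Define
\[
L=\langle\,\beta,S\mid\text{(R1)}\,\rangle\qquad\text{and}\qquad
G_1=\langle\,S,Y,X,\delta_v\ (v\in P)\mid\text{(R2), (R3)}\,\rangle.
\]

\begin{lemma}\label{lem:hnn}
\begin{enumerate}
\item The group $F(S)$ embeds in $L$ and in $G$.
\item The letters $\{\delta\}\cup X$ freely generate a free subgroup of $G_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $L$ is an ascending HNN-extension of $F(S)$. A geodesic word in $L$ is taut in $G$, so $L$ embeds in $G$ by Lemma~\ref{lem:taut}. This gives (1).

When two long sides or their inverses are concatenated, at most one letter of each cancels unless they are mutually inverse. So the words $\omega(e)$ are a free basis for the subgroup they generate, and so are the words $X_{x,y}$.

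Let $G_\delta=\langle S,Y,\delta_v\mid\text{(R2)}\rangle$. Its presentation complex is obtained from the rose on $S\cup Y$ by attaching $E\times[0,1]$. One end is attached by the labelling of $E$, which is $\pi_1$-injective because $E$ is folded. The other is attached by $\omega$, which is $\pi_1$-injective by the previous paragraph. So $G_\delta$ is an HNN-extension of $F(S\cup Y)$. In particular it contains $F(Y)$, and $\langle\delta\rangle$ is an infinite cyclic subgroup meeting $F(Y)$ trivially.

Let $G_X=\langle X,Y\mid\text{(R3)}\rangle$. This is a multiple ascending HNN-extension of $F(X)$, and killing $X$ retracts it onto $F(Y)$. So it contains $F(X)$ and $F(Y)$, and these meet trivially.

Thus $G_1=G_\delta\ast_{F(Y)}G_X$, and (2) follows from the normal form theorem for amalgams.
\end{proof}

\section{The lower bound}\label{sec:lower}

Here we send noise out towards $\beta^{-\infty}$. Fix $x\in X$ and $s\in S$. The word $\sigma(s)$ begins with $s$, so $s\in P$. For $n\geq1$, define
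\[
b_n=\beta^{-n}s\,\beta^n\,\delta^n\,\delta_s\qquad\text{and}\qquad g_n=b_n\,x\,b_n^{-1}.
\]

\begin{lemma}\label{lem:gn}
For all $n\geq1$, we have $g_n\in K_1$.
\end{lemma}

\begin{proof}
Suppose a positive word $u$ on $S\cup Y$ labels a path in $E$ from $v$ to $v'$. Let $\omega(u)$ be the concatenation of the words $\omega(e)$ along that path. Then (R2) gives
\begin{equation}\label{eq:pass}
u\,\delta_{v'}=\delta_v\,\omega(u).
\end{equation}
Define the \emph{signal} of $u$ to be the word left on deleting its $Y$-letters. If $u$ has signal $\sigma(u')$, then it labels a closed path at $\varnothing$, and $\omega(u)$ has signal $u'$.

Start with $u_0=\sigma^n(s)=\beta^{-n}s\beta^n$. Applying \eqref{eq:pass} $n$ times gives $u_0\delta^n=\delta^nu_n$, where $u_n$ is a positive word with signal $s$. This $u_n$ labels a path from $\varnothing$ to $s$ that uses no closing edge. So $u_n\delta_s=\delta\nu_n$ for a positive word $\nu_n$ on $Y$. Therefore $b_n=\delta^{n+1}\nu_n$ in $G$.

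By (R3), $yF(X)y^{-1}\subseteq F(X)$ for all $y\in Y$. So $\nu_nx\nu_n^{-1}\in F(X)$, and
\[
g_n=\delta^{n+1}\,(\nu_nx\nu_n^{-1})\,\delta^{-(n+1)}\in K_1.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:lower}
The elements $g_n$ have infinite order. The points $g_n^{+\infty}$ differ from $\beta^{\pm\infty}$ and converge to $\beta^{-\infty}$.
\end{prop}

\begin{proof}
The infinite word $b_nxxx\cdots$ is freely reduced and contains no two-letter subword of a long side or its inverse. So it is taut. By Lemma~\ref{lem:taut}, $x$ has infinite order, and these words label uniform quasi-geodesic rays with endpoints $g_n^{+\infty}$. The $n$th ray begins with $\beta^{-n}$, so the endpoints converge to $\beta^{-\infty}$. Since $g_n$ has height $0$, it has no non-trivial power in common with $\beta$. So it shares no fixed point with $\beta$.
\end{proof}

\section{The upper bound}\label{sec:upper}

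\subsection{A graph that confines the noise}

Let $T$ be the smallest set of positive words on $S$ that contains $\varnothing$ and contains $\sigma(t)v$ whenever $t\in T$ and $v\in P$. So the non-empty elements of $T$ are the words
\begin{equation}\label{eq:digits}
\sigma^m(v_m)\,\sigma^{m-1}(v_{m-1})\cdots\sigma(v_1)\,v_0
\end{equation}
with $m\geq0$, all $v_i\in P$, and $v_m\neq\varnothing$. These are digit expansions in the style of Dumont and Thomas \cite{DT89}.

Because the words $\sigma(s)$ have distinct first letters, a word has at most one expression as $\sigma(t)v$ with $t$ positive and $v\in P$. Every element of $T$ has such an expression with $t\in T$. In particular,
\begin{equation}\label{eq:desub}
\text{if $t$ is positive and $\sigma(t)\in T$, then $t\in T$.}
\end{equation}

Define a directed labelled graph $\mathcal T$ with vertex set $T$ and the following edges.
\begin{itemize}
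\item For $s\in S$, there is an edge $t\to ts$ labelled $s$ whenever $t$ and $ts$ are both in $T$.
\item For $t\in T$ and $v\in P$, there is an edge $\sigma(t)v\to t$ labelled $\delta_v$.
\item At every vertex there is a loop labelled $z$ for each $z\in X\cup Y$.
\end{itemize}
The uniqueness just noted shows that $\mathcal T$ is folded. The letter $\delta$ labels a loop at $\varnothing$, so every word on $\{\delta\}\cup X$ labels a closed path there. The purpose of $\mathcal T$ is that Dehn's algorithm cannot take us out of it:

\begin{lemma}\label{lem:closed}
Let $r$ be a cyclic permutation of a relator of type \textup{(R2)} or \textup{(R3)}, or of its inverse. Suppose $u$ is a prefix of $r$ with more than $74$ letters. Then every path in $\mathcal T$ labelled $u$ extends to a closed path labelled $r$.
\end{lemma}

\begin{proof}
As $\mathcal T$ is folded, it is enough to find a closed path reading the relator that agrees with the given path at one letter of $u$. For (R3) this is immediate, since every letter involved labels a loop at every vertex.

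Consider (R2) for an edge $e\colon v\to v'$ with label $a$. Suppose first that $e$ is not a closing edge. For every $t\in T$, the short side $\delta_v^{-1}a\delta_{v'}$ labels the path
\[
t,\quad\sigma(t)v,\quad\sigma(t)v',\quad t,
\]
and $\omega(e)$ labels a sequence of loops at $t$. The given path reads some letter of $\omega(e)$ at some vertex $t$, so this closed path serves.

Now suppose $e$ is the closing edge for $s$, so that $va=\sigma(s)$ and $v'=\varnothing$. Whenever $t$ and $ts$ are both in $T$, the short side labels the path
\[
t,\quad\sigma(t)v,\quad\sigma(ts),\quad ts,
\]
and $\omega(e)$ also labels a path from $t$ to $ts$. The letters of $r$ outside $u$ form a block of length at most $37$. The middle letter $s$ of $\omega(e)$ is separated from the short side by $54$ letters in each direction. So $u$ includes that middle letter, or else it includes the whole short side.

In the first case, the given path crosses an edge $t\to ts$ at that letter. In the second, it reads the short side from some vertex $t$, up to reversal, and so visits $\sigma(t)va=\sigma(ts)$. Then $ts\in T$ by \eqref{eq:desub}. In both cases we have the closed path we need.
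\end{proof}

\begin{cor}\label{cor:K1form}
Every non-empty reduced word $h$ on $\{\delta\}\cup X$ equals in $G_1$ a freely reduced word $twf$ such that
\begin{enumerate}
\item $t\in T$ and $f$ is a word on $S$,
\item $w$ is non-empty, and its first and last letters are not in $S^{\pm1}$, and
\item $w$ shares no subword of more than $74$ letters with a cyclic permutation of a relator of type \textup{(R2)} or \textup{(R3)}, or of its inverse.
\end{enumerate}
\end{cor}

\begin{proof}
Among the words that equal $h$ in $G_1$ and label closed paths at $\varnothing$ in $\mathcal T$, take a shortest. It is freely reduced because $\mathcal T$ is folded. It has no subword of the kind in (3), since Lemma~\ref{lem:closed} would let us replace that subword by a shorter one.

Let $t$ be its maximal prefix on $S^{\pm1}$. A reduced word on $S$ that labels a path from $\varnothing$ is equal to the terminal vertex of that path. So $t\in T$. If $t$ were the whole word, then its path would be closed and $t$ would be empty, contrary to Lemma~\ref{lem:hnn}(2). So the word has a letter outside $S^{\pm1}$, and we take $f$ to be its maximal suffix on $S^{\pm1}$.
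\end{proof}

\subsection{Quasi-geodesics between points of $K$}

\begin{prop}\label{prop:form}
Suppose
\[
h=\beta^{n_0}h_1\beta^{n_1}\cdots h_k\beta^{n_k},
\]
where $k\geq1$, the $h_i$ are non-empty reduced words on $\{\delta\}\cup X$, and $n_i\neq0$ for $0<i<k$. Then there is a non-trivial taut path from $1$ to $h$ in the Cayley complex of $G$ that, for each $i$, passes through a point of
\[
\beta^{n_0}h_1\beta^{n_1}\cdots h_{i-1}\beta^{n_{i-1}}\,T.
\]
\end{prop}

\begin{proof}
Replace each $h_i$ by a word $t_iw_if_i$ as in Corollary~\ref{cor:K1form}. Call the maximal subwords on $S^{\pm1}\cup\{\beta^{\pm1}\}$ of the result its \emph{syllables}. Replace each syllable by a geodesic word for the element of $L$ it represents. The resulting word $\alpha$ represents $h$. Its path reaches the required point at the start of what was $w_i$. It remains to show that $\alpha$ is taut.

A syllable inside some $w_i$ is a non-empty reduced word on $S$, so it is non-trivial in $L$ by Lemma~\ref{lem:hnn}(1). For the same reason, if it is replaced by a single letter of $S^{\pm1}$, then it was that letter already. The syllable $f_i\beta^{n_i}t_{i+1}$ between $w_i$ and $w_{i+1}$ has non-zero height, so its replacement contains $\beta^{\pm1}$. Thus no interior syllable disappears, and $\alpha$ is freely reduced.

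Suppose $u$ is a common subword of $\alpha$ and a cyclic permutation of a relator or its inverse. If the relator has type (R1), then $u$ lies in a geodesic syllable, so $|u|\leq56$.

Otherwise $u$ contains no $\beta^{\pm1}$ and no two adjacent letters from $S^{\pm1}$. Delete the first or last letter of $u$ if it is in $S^{\pm1}$. In what remains, each letter from $S^{\pm1}$ is an entire syllable of $\alpha$. So it lies inside some $w_i$ and was not changed. What remains of $u$ is therefore a subword of one of the original $w_i$, and $|u|\leq74+2<84$.
\end{proof}

\subsection{Why only one point?}

The set $T$ is far from being a single ray in the tree $F(S)$. Nevertheless, $\beta$ folds all of it towards one point.

\begin{lemma}\label{lem:T}
In $\partial G$, we have $\Lambda(T)=\{\beta^{-\infty}\}$.
\end{lemma}

\begin{proof}
Write $t\in T\ssm\{\varnothing\}$ as in \eqref{eq:digits}. For $0\leq j\leq m$, put
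\[
t_j=\sigma^j(v_m)\,\sigma^{j-1}(v_{m-1})\cdots v_{m-j}\qquad\text{and}\qquad p_j=\beta^{j-m}t_j.
\]
Then $p_0=\beta^{-m}v_m$, $p_{j+1}=p_j\,\beta\,v_{m-j-1}$ and $p_m=t$. The steps have bounded length and $p_j$ has height $j-m$. So $\beta^{-m},p_0,\ldots,p_m$ is a quasi-geodesic with constants independent of $t$.

Consider the triangle formed by this quasi-geodesic, the geodesic $1,\beta^{-1},\ldots,\beta^{-m}$, and a geodesic $[1,t]$. There is a constant $D_1$, independent of $t$, such that each $\beta^{j-m}$ with $0\leq j\leq m$ is within $D_1$ of $[1,t]$ or of some $p_k$. In the latter case, comparing heights gives $|k-j|\leq D_1$. Then
\[
d(1,t_j)=d(\beta^{j-m},p_j)\leq D_2
\]
for another constant $D_2$.

Now $t_j$ is a positive word of length at least $2^j$, since $v_m\neq\varnothing$. As $F(S)$ embeds in $G$, only finitely many positive words on $S$ lie in the ball of radius $D_2$. So there is a $j$, independent of $t$, for which the latter case cannot occur. Thus $[1,t]$ passes within $D_1$ of $\beta^{j-m}$ whenever $m\geq j$. The set $T$ is infinite, and each $m$ accounts for only finitely many of its elements. The result follows.
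\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seed}]
The group $G$ is hyperbolic by Lemma~\ref{lem:pieces}. Non-zero powers of $\beta$ have non-zero height. Every other non-empty reduced word on $\{\beta,\delta\}\cup X$ is non-trivial in $G$ by Proposition~\ref{prop:form} and Lemma~\ref{lem:taut}. So $K$ is free on these letters.

The positive powers of $g_n$ lie in $K_1\ssm\{1\}\subseteq K^+$ by Lemma~\ref{lem:gn}. So Proposition~\ref{prop:lower} shows that $\beta^{-\infty}$ is a limit of points of $\Lambda(K^+)\ssm\{\beta^{\pm\infty}\}$. It is also in $\Lambda(K^-)$, since $K^-$ contains the powers of $\beta$.

Conversely, suppose $k_n\in K^+$ and $k'_n\in K^-$ both converge to $\zeta\in\partial G$. The reduced word for $k_n$ begins with a non-trivial element of $K_1$, while $k'_n$ is trivial or begins with a power of $\beta$. So, when $(k'_n)^{-1}k_n$ is written as in Proposition~\ref{prop:form}, the first $K_1$-factor of $k_n$ is one of the $h_i$, and the product that precedes it is $(k'_n)^{-1}$. Translating by $k'_n$, we get a taut path from $k'_n$ to $k_n$ through a point of $T$. These points of $T$ converge to $\zeta$ by Lemma~\ref{lem:taut}. So $\zeta=\beta^{-\infty}$ by Lemma~\ref{lem:T}.
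\end{proof}

\section{Leveraging our groups}\label{sec:leverage}

\subsection{Arbitrary one-ended subgroups}

To get a connected limit set we amalgamate along $K$, a strategy that goes back to \cite{Kap99} and is also used in \cite{MO14, DR24}. The point to check is that the new connections do not join up the teeth of our comb.

\begin{prop}\label{prop:amalgam}
Suppose $H$ is a finitely generated one-ended group containing a copy of $K$. Suppose $\Gamma=H\ast_KG$ is hyperbolic and $G$ is quasiconvex in $\Gamma$. Then $\Lambda(H)$ is connected but not locally connected.
\end{prop}

\begin{proof}
Connectivity is Lemma~\ref{lem:connected}. Generate $\Gamma$ by the union of finite generating sets for $H$ and $G$. Choose a $K$-equivariant nearest-point projection $\rho\colon\Gamma\to G$, and let $D$ be as in Section~\ref{sec:prelim}.

Associate to $\gamma\in\Gamma$ the edge $\gamma K$ of the Bass--Serre tree. Adjacent elements of $\Gamma$ give equal or adjacent edges. So every path in the Cayley graph from $H$ to $G$ visits $K$, and hence $\rho(H)=K$. Define
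\[
H^\pm=H\cap\rho^{-1}(K^\pm),\qquad A=\Lambda(H^+),\qquad A'=\Lambda(H^-).
\]
Then $\Lambda(H)=A\cup A'$. We verify the hypotheses of Lemma~\ref{lem:criterion}. The first holds because $\beta^jK^+\subseteq K^-$ for $j\neq0$. The third holds by Theorem~\ref{thm:seed}, because $K^+\subseteq H^+$.

For the second, suppose two sequences $\gamma_n$ and $\gamma'_n$ in $\Gamma$ converge to the same point $\zeta\in\partial\Gamma$. The geodesics joining them leave every ball. So along any subsequence on which one of $\rho(\gamma_n)$ and $\rho(\gamma'_n)$ is bounded, we eventually have
\begin{equation}\label{eq:close}
d(\rho(\gamma_n),\rho(\gamma'_n))\leq D.
\end{equation}
If neither has a bounded subsequence, then both converge to $\zeta$, since they lie within $D$ of $[1,\gamma_n]$ and $[1,\gamma'_n]$ respectively.

Let $B$ be the set of elements of $K^+$ within distance $D$ of $K^-$. Elements of $K$ that are at most $D$ apart in $\Gamma$ are boundedly far apart in the Cayley tree of $K$, and every path in that tree from $K^+$ to $K^-$ visits $1$. So $B$ is finite. Let $C=\Lambda(\rho^{-1}(B))$, which is compact. It contains neither of $\beta^{\pm\infty}$, for otherwise \eqref{eq:close} would fail with $\gamma_n\in\rho^{-1}(B)$ and $\gamma'_n=\beta^{\pm n}$.

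Now let $\zeta\in A\cap A'$, and take $\gamma_n\in H^+$ and $\gamma'_n\in H^-$ converging to it. If both projections converge to $\zeta$, then $\zeta\in\Lambda(K^+)\cap\Lambda(K^-)=\{\beta^{-\infty}\}$. Otherwise \eqref{eq:close} puts infinitely many $\rho(\gamma_n)$ in $B$, and so $\zeta\in C$. Thus $A\cap A'\subseteq\{\beta^{-\infty}\}\cup C$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By \cite[Theorem~C]{Kap99}, $H$ has a malnormal quasiconvex free subgroup of rank two. That subgroup has malnormal subgroups of every finite rank, and these are again malnormal and quasiconvex in $H$. Identify one of the appropriate rank with $K$, and let $\Gamma=H\ast_KG$.

We argue as in \cite[Section~6.1]{DR24}. The group $H$ is hyperbolic relative to $K$ \cite[Theorem~7.11]{Bow12}, so $\Gamma$ is hyperbolic relative to $G$ \cite[Theorem~0.1(2)]{Dah03}. As $G$ is hyperbolic, so is $\Gamma$ \cite[Corollary~2.41]{Osi06}. Peripheral subgroups are undistorted \cite[Lemma~5.4]{Osi06}, so $G$ is quasiconvex in $\Gamma$. Proposition~\ref{prop:amalgam} now applies.
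\end{proof}

\subsection{A complex of right-angled polygons}

For Theorem~\ref{thm:A} we choose the amalgam more carefully. Call a finite connected $2$-complex \emph{admissible} if all its faces are $24$-gons, every edge lies in a face, and no vertex link has a cycle of length less than four. We metrize its faces as regular right-angled hyperbolic $24$-gons. Its universal cover is then $\CAT(-1)$ by the link condition, so its fundamental group is torsion-free and hyperbolic.

List $X$ in order as $x_1,\ldots,x_n$, noting that $n$ is even. Let $k=2(n+2)$, and define $q$ by $2q=46+21k$. Let $\Sigma$ be the group with generators $\beta,\delta,x_1,\ldots,x_n,c_1,\ldots,c_q$ and the one relation
\begin{equation}
[\beta,\delta]\,[x_1,x_2]\cdots[x_{n-1},x_n]=c_1^2c_2^2\cdots c_q^2.\tag{R4}
\end{equation}
This is the fundamental group of a closed non-orientable surface. By the Freiheitssatz, $\{\beta,\delta\}\cup X$ freely generates a copy of $K$ in $\Sigma$. So $\Gamma=\Sigma\ast_KG$ is presented by (R1)--(R4). We call the left and right sides of (R4) its short and long sides.

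\begin{prop}\label{prop:polygons}
The group $\Gamma$ is the fundamental group of an admissible complex, and $G$ is quasiconvex in $\Gamma$.
\end{prop}

\begin{proof}
In each of (R1)--(R4), the short side has some length $j$ and the long side has length $46+21j$. Indeed $j=3$ for (R1)--(R3), and $j=k$ for (R4). In the corresponding $2$-cell of the presentation complex, draw $j+1$ disjoint chords, one from each vertex of the short side to a vertex of the long side. Place them so as to divide the long side into arcs of lengths
\[
23,\ 21,\ 21,\ \ldots,\ 21,\ 23.
\]
This cuts the cell into $24$-gons. Let $Z$ be the resulting one-vertex complex.

The link of $Z$ is the link of the presentation complex with each corner that receives a chord subdivided into two edges. Call a corner \emph{long} if it lies between two letters of a long side, and \emph{short} otherwise. Every short corner is subdivided. The relators are cyclically reduced, so no corner is a loop in the link. A cycle of length less than four would therefore consist either of three long corners or of two corners with the same endpoints, at least one of them long.

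Long sides are positive words, so a long corner joins the terminal end of one letter to the initial end of another. The long corners thus form a bipartite graph, which rules out the first possibility.

The second would require a two-letter subword of a long side to occur again in a relator or its inverse. Among (R1)--(R3), Lemma~\ref{lem:pieces} prevents this. The two-letter subwords of $c_1^2\cdots c_q^2$ occur only once. The remaining corners of (R4) involve $\beta$ or $\delta$, or pair a $c$-letter with an $X$-letter, or pair two $X$-letters whose indices differ by $\pm1$. None of these occurs in a long side. So $Z$ is admissible.

Let $Z_G\subseteq Z$ be the subcomplex coming from (R1)--(R3). Every edge of the link of $Z$ that is not in the link of $Z_G$ has an endpoint outside the link of $Z_G$. So a path that leaves the link of $Z_G$ and returns has length at least $\pi$. Hence $Z_G$ is locally convex in $Z$, and $G$ is quasiconvex in $\Gamma$.
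\end{proof}

\subsection{Real hyperbolic space}

For $N\geq3$, consider the Coxeter group
\[
W_N=\langle\,u_1,\ldots,u_N\mid u_i^2=1,\ (u_iu_j)^{12}=1\text{ for }i\neq j\,\rangle.
\]

\begin{lemma}\label{lem:WN}
The group $W_N$ acts faithfully and discretely on $\Hy^{N-1}$, with orbit maps that are quasi-isometric embeddings.
\end{lemma}

\begin{proof}
Let $\kappa=\cos(\pi/12)$. Give $\mathbb R^N$, with basis $e_1,\ldots,e_N$, the form for which $\langle e_i,e_i\rangle=1$ and $\langle e_i,e_j\rangle=-\kappa$ when $i\neq j$. Its eigenvalues are $1+\kappa$, with multiplicity $N-1$, and $1-(N-1)\kappa<0$. So it has signature $(N-1,1)$. The vector $-\sum e_i$ is timelike and pairs positively with every $e_i$. By \cite{Vin85}, the reflections in the hyperplanes $e_i^\perp$ define a faithful discrete action of $W_N$ on $\Hy^{N-1}$, with fundamental polyhedron
\[
\Pi=\{z\in\Hy^{N-1}:\langle z,e_i\rangle\geq0\text{ for all }i\}.
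\]

Define $\varepsilon$ by $\sinh\varepsilon=1/3$. If $e$ is the sum of three distinct $e_i$, then $\langle e,e\rangle=3-6\kappa<-1$. So $|\langle z,e\rangle|>1$ for all $z\in\Hy^{N-1}$, by the reverse Cauchy--Schwarz inequality. It follows that the $\varepsilon$-ball about a point $z\in\Pi$ meets at most two of the hyperplanes $e_i^\perp$.

The reflections in those hyperplanes generate a finite group, whose elements have word length at most $12$. Given a point in the ball, repeatedly reflect it in one of those hyperplanes that separates it from $\Pi$. This never increases its distance from $z$, and it ends with a point of $\Pi$. So the ball is covered by the translates $w\Pi$ with $|w|\leq12$.

Fix $o$ in the interior of $\Pi$. Follow a geodesic from $o$ to $wo$ in steps of length less than $\varepsilon$, applying this observation at each step. We find that $|w|\leq12\,(d(o,wo)/\varepsilon+1)$. The reverse linear bound holds for any isometric action.
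\end{proof}

\begin{prop}\label{prop:coxeter}
If $Z$ is admissible, then a finite-index subgroup of $\Gamma=\pi_1Z$ embeds quasi-isometrically as a subgroup of some $W_N$.
\end{prop}

\begin{proof}
\emph{Classes of edges.} In the universal cover $\widetilde Z$, declare two edges equivalent if they are an even number of steps apart around a face, and consider the equivalence relation this generates. Let $\mathcal C$ be a class. Take one copy of a face for each of its two sets of twelve alternating edges that lies in $\mathcal C$, and glue these copies along those edges. This gives a connected complex $\mathcal N$ with a map to $\widetilde Z$.

Each vertex of one of these polygons lies on exactly one of its distinguished edges. So each vertex link of $\mathcal N$ maps isomorphically onto the star of a vertex in a link of $\widetilde Z$. These links have no cycles of length less than four, so a path that leaves such a star and returns has length at least $\pi$. Thus $\mathcal N\to\widetilde Z$ is a local isometry, and it embeds $\mathcal N$ as a convex subcomplex \cite[Proposition~II.4.14]{BH99}. This has two consequences.
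\begin{enumerate}
\item[(a)] Distinct edges of $\mathcal C$ have no common vertex.
\item[(b)] If $e,f,e'$ is a non-backtracking edge path with $e,e'\in\mathcal C$, then it follows the boundary of a face.
\end{enumerate}
For (b), convexity puts $f$ in $\mathcal N$. By (a), it is a non-distinguished edge of one of the polygons, and its neighbours in that polygon are $e$ and $e'$.

\emph{A finite cover.} The stabilizer $\Gamma_{\mathcal C}$ of $\mathcal C$ acts cocompactly on $\mathcal N$, so it is quasiconvex. Subdividing each face of $Z$ into $24$ squares gives a non-positively curved square complex. So, by Agol \cite{Ago13} and Haglund--Wise \cite{HW08}, every quasiconvex subgroup of $\Gamma$ is separable.

Consider the elements $\gamma\notin\Gamma_{\mathcal C}$ for which an edge of $\gamma\mathcal C$ meets an edge of $\mathcal C$ or is joined to one by an edge. They form finitely many double cosets of $\Gamma_{\mathcal C}$. So some finite-index subgroup containing $\Gamma_{\mathcal C}$ misses them all. Choose such a subgroup for a representative of each of the finitely many $\Gamma$-orbits of classes. Let $\Gamma'$ be the normal core of their intersection.

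Number the $\Gamma'$-orbits of classes from $1$ to $N$, enlarging $N$ to $3$ if necessary. Label each edge of $\widetilde Z$ by $u_i$ if its class is in the $i$th orbit. By the choice of $\Gamma'$, statements (a) and (b) remain true for edges with a common label in place of edges in a common class.

\emph{The map to $W_N$.} Around each face we read $(u_iu_j)^{12}$ for some $i\neq j$. As $\widetilde Z$ is simply connected, the labels define a map from its $1$-skeleton to the Cayley graph of $W_N$. This map is equivariant with respect to a homomorphism $\Gamma'\to W_N$. Here the Cayley graph has a single edge joining $w$ to $wu_i$. Attaching one $24$-gon for each coset of each $\langle u_i,u_j\rangle$ makes it a simply connected $2$-complex. Two consecutive edges lie in only one face, so this complex satisfies $C'(1/20)$.

Take a geodesic in the $1$-skeleton of $\widetilde Z$. Its image does not backtrack, by (a). Suppose it has a subpath of length at least three whose label alternates between two letters. By (b), each three consecutive edges of that subpath follow a face. A corner determines its face, since links have no cycles of length two. So the whole subpath follows a single face, and as it is geodesic, its length is at most $12$. The image of our geodesic is therefore taut.

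By Lemma~\ref{lem:taut}, the map of $1$-skeleta is a quasi-isometric embedding, and so is $\Gamma'\to W_N$. The kernel is then finite, and hence trivial because $\Gamma$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\Gamma=\Sigma\ast_KG$ be the group presented by (R1)--(R4). By Propositions~\ref{prop:polygons} and \ref{prop:amalgam}, $\Gamma$ is hyperbolic and $\Lambda(\Sigma)\subseteq\partial\Gamma$ is connected but not locally connected.

By Proposition~\ref{prop:coxeter} and Lemma~\ref{lem:WN}, a finite-index subgroup $\Gamma'$ of $\Gamma$ acts faithfully on some $\Hy^d$ with an orbit map that is a quasi-isometric embedding. So $\Gamma'$ is convex cocompact, and the orbit map extends to a topological embedding $\partial\Gamma=\partial\Gamma'\to S^{d-1}$.

Let $\Sigma'$ be a finite-index subgroup of $\Sigma\cap\Gamma'$ that is the fundamental group of an orientable surface. It has finite index in $\Sigma$, so $\Lambda(\Sigma')=\Lambda(\Sigma)$. The limit set of $\Sigma'$ in $S^{d-1}$ is the image of this set under the embedding. It is therefore connected but not locally connected.
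\end{proof}

\begin{thebibliography}{McM01}

\bibitem[Ago13]{Ago13} I.~Agol, The virtual Haken conjecture (with an appendix by I.~Agol, D.~Groves and J.~Manning), \emph{Doc. Math.} 18 (2013), 1045--1087.

\bibitem[AM96]{AM96} J.~W.~Anderson and B.~Maskit, On the local connectivity of limit sets of Kleinian groups, \emph{Complex Variables Theory Appl.} 31 (1996), 177--183.

\bibitem[BR13]{BR13} O.~Baker and T.~R.~Riley, Cannon--Thurston maps do not always exist, \emph{Forum Math. Sigma} 1 (2013), e3.

\bibitem[BM91]{BM91} M.~Bestvina and G.~Mess, The boundary of negatively curved groups, \emph{J. Amer. Math. Soc.} 4 (1991), 469--481.

\bibitem[Bow12]{Bow12} B.~H.~Bowditch, Relatively hyperbolic groups, \emph{Internat. J. Algebra Comput.} 22 (2012), 1250016.

\bibitem[BH99]{BH99} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bri00]{Bri00} P.~Brinkmann, Hyperbolic automorphisms of free groups, \emph{Geom. Funct. Anal.} 10 (2000), 1071--1089.

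\bibitem[CT07]{CT07} J.~W.~Cannon and W.~P.~Thurston, Group invariant Peano curves, \emph{Geom. Topol.} 11 (2007), 1315--1355.

\bibitem[Dah03]{Dah03} F.~Dahmani, Combination of convergence groups, \emph{Geom. Topol.} 7 (2003), 933--963.

\bibitem[DR24]{DR24} P.~Dani and T.~Riley, Fractional distortion in hyperbolic groups, arXiv:2403.08645.

\bibitem[DT89]{DT89} J.-M.~Dumont and A.~Thomas, Syst\`emes de num\'eration et fonctions fractales relatifs aux substitutions, \emph{Theoret. Comput. Sci.} 65 (1989), 153--169.

\bibitem[HW08]{HW08} F.~Haglund and D.~T.~Wise, Special cube complexes, \emph{Geom. Funct. Anal.} 17 (2008), 1551--1620.

\bibitem[Kap99]{Kap99} I.~Kapovich, A non-quasiconvexity embedding theorem for hyperbolic groups, \emph{Math. Proc. Cambridge Philos. Soc.} 127 (1999), 461--486.

\bibitem[Kap05]{Kap05} M.~Kapovich, Representations of polygons of finite groups, \emph{Geom. Topol.} 9 (2005), 1915--1951.

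\bibitem[Kap08]{Kap08} M.~Kapovich, Kleinian groups in higher dimensions, in \emph{Geometry and dynamics of groups and spaces}, Progr. Math. 265, Birkh\"auser, 2008.

\bibitem[MO14]{MO14} Y.~Matsuda and S.~Oguni, On Cannon--Thurston maps for relatively hyperbolic groups, \emph{J. Group Theory} 17 (2014), 41--47.

\bibitem[MW02]{MW02} J.~P.~McCammond and D.~T.~Wise, Fans and ladders in small cancellation theory, \emph{Proc. London Math. Soc.} 84 (2002), 599--644.

\bibitem[McM01]{McM01} C.~T.~McMullen, Local connectivity, Kleinian groups and geodesics on the blowup of the torus, \emph{Invent. Math.} 146 (2001), 35--91.

\bibitem[Min94]{Min94} Y.~N.~Minsky, On rigidity, limit sets, and end invariants of hyperbolic 3-manifolds, \emph{J. Amer. Math. Soc.} 7 (1994), 539--588.

\bibitem[Mit98a]{Mit98a} M.~Mitra, Cannon--Thurston maps for hyperbolic group extensions, \emph{Topology} 37 (1998), 527--538.

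\bibitem[Mit98b]{Mit98b} M.~Mitra, Cannon--Thurston maps for trees of hyperbolic metric spaces, \emph{J. Differential Geom.} 48 (1998), 135--164.

\bibitem[Mj14]{Mj14} M.~Mj, Cannon--Thurston maps for surface groups, \emph{Ann. of Math.} 179 (2014), 1--80.

\bibitem[Mj18]{Mj18} M.~Mj, Cannon--Thurston maps, \emph{Proceedings of the International Congress of Mathematicians, Rio de Janeiro 2018}, Vol.~II.

\bibitem[Osi06]{Osi06} D.~V.~Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, \emph{Mem. Amer. Math. Soc.} 179 (2006), no.~843.

\bibitem[Pre26]{X26} \emph{A real hyperbolic convex cocompact group with a free subgroup without Cannon--Thurston map and another free subgroup with proper conjugation}, preprint, arXiv:2612.12693.

\bibitem[Rip82]{Rip82} E.~Rips, Subgroups of small cancellation groups, \emph{Bull. London Math. Soc.} 14 (1982), 45--47.

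\bibitem[Swa96]{Swa96} G.~A.~Swarup, On the cut point conjecture, \emph{Electron. Res. Announc. Amer. Math. Soc.} 2 (1996), 98--100.

\bibitem[Vin85]{Vin85} \`E.~B.~Vinberg, Hyperbolic reflection groups, \emph{Russian Math. Surveys} 40 (1985), 31--75.

\bibitem[Wis98]{Wis98} D.~T.~Wise, Incoherent negatively curved groups, \emph{Proc. Amer. Math. Soc.} 126 (1998), 957--964.

\bibitem[Wis03]{Wis03} D.~T.~Wise, A residually finite version of Rips's construction, \emph{Bull. London Math. Soc.} 35 (2003), 23--29.

\end{thebibliography}

\end{document}
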